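\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,top=3cm,bottom=3cm,left=3cm,right=3cm]{geometry}

\newtheorem{Theo}{Theorem}[section]
\newtheorem{Lemma}[Theo]{Lemma}
\newtheorem{Cor}[Theo]{Corollary}
\newtheorem{Prop}[Theo]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Theo]{Definition}
\newtheorem{Rem}[Theo]{Remark}
\newtheorem{Ex}[Theo]{Example}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Fp}{\mathbb{F}_p}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}

\title{Generalized Hilbert-Kunz function of two-dimensional local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the generalized Hilbert-Kunz function of a module $M$ over an arbitrary two-dimensional Noetherian local ring with residue field algebraic over $\Fp$ is eventually a quasi-polynomial: $gHK(M,q)=e_{gHK}(M)q^2+\beta(q)q+\gamma(q)$, with rational coefficients, $\beta$ periodic and $\gamma$ eventually periodic. In particular the Hilbert-Kunz series is rational. Over a finite residue field the period is bounded in terms of the ring and the size of a presentation of $M$. Over any residue field the formula holds with real coefficients and $\gamma$ bounded. Moreover we characterize the complete rings with perfect residue field for which the linear term always vanishes, and in the normal case we bound $\gamma$ uniformly in $M$.
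\end{abstract}

\maketitle

\section*{Introduction}
Let $(R,\m,k)$ be a Noetherian local ring of prime characteristic $p$. Modules over $R$ are finitely generated, $q$ stands for $p^e$, and $F^{e*}$ is the base change along the $e$-th power of the Frobenius homomorphism. The \emph{generalized Hilbert-Kunz function} and \emph{multiplicity} of a module $M$ are
\begin{equation*}
gHK(M,q):=l_R\big(H^0_{\m}(F^{e*}M)\big),\qquad e_{gHK}(M):=\lim_{e\rightarrow+\infty}\frac{gHK(M,q)}{q^{\dim R}},
\end{equation*}
provided that the limit exists. For $M=R/I$ with $I$ primary to $\m$ they are the classical invariants of \cite{Mon83}. We call a function of $q$ (eventually) periodic if it is so as a function of $e$.

These notions go back to Epstein and Yao \cite{EY17}. The limit exists for excellent equidimensional isolated singularities by Dao and Smirnov \cite{DS20}, while in high dimension it can be infinite or fail to exist, by Truong and Yen \cite{TY26}. Much more is known for a two-dimensional normal standard graded domain over an algebraically closed field $k$. Extending \cite{Bre07}, Brenner and Caminata \cite[Theorem 3.2]{BC18} proved that every graded module satisfies
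\begin{equation}\label{eqBC}
gHK(M,q)=e_{gHK}(M)q^2+\gamma(q),
\end{equation}
with $e_{gHK}(M)$ rational, $\gamma$ bounded, and $\gamma$ eventually periodic if $k=\overline{\mathbb{F}}_p$. Without a grading, Huneke, McDermott and Monsky \cite[Corollary 2.2]{HMM04} showed that the classical function is $\alpha q^2+O(1)$, with $\alpha$ real, for complete normal two-dimensional rings with finite residue field, and they suggested that the coefficient of $q^{\dim R-2}$ might be periodic. Monsky and Teixeira \cite{MT06} described the whole function for the surfaces $z^D=h(x,y)$ over a finite field. The general question of when Hilbert-Kunz functions are quasi-polynomials is discussed in \cite{Cha21}.

In this paper we determine the shape of the function, constant term included, with no hypothesis on the two-dimensional ring other than one on its residue field. The ring need not be graded, normal, reduced or equidimensional. We prove in Theorem \ref{main} that if $k$ is algebraic over $\Fp$, then every module satisfies
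\begin{equation*}
gHK(M,q)=e_{gHK}(M)q^2+\beta(q)q+\gamma(q),
\end{equation*}
where all coefficients are rational, $\beta$ is periodic and $\gamma$ is eventually periodic. Hence the series $\sum_e gHK(M,p^e)z^e$ is a rational function. If $k$ is finite, one period works for all modules with a given number of generators and relations. The linear term cannot be omitted, and the statement is false in dimension three (Example \ref{exsharp}). For other residue fields we obtain the same formula with real coefficients and bounded $\gamma$, and we make no claim on the periodicity of $\gamma$. For graded modules over graded rings the multiplicity is rational over every field (Corollary \ref{graded}).

In the last section we ask for which rings \eqref{eqBC} holds as it stands, with $\gamma$ bounded. For complete rings with perfect residue field, this happens for all modules exactly when there is no associated prime of dimension one and the punctured spectrum is geometrically unibranch (Theorem \ref{unibranch}). In the normal case we prove in addition that
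\begin{equation*}
|\gamma(q)|\leq C(m+n)
\end{equation*}
for all $q$ and all modules with $m$ generators and $n$ relations, where $C$ depends only on the ring (Theorem \ref{uniform}). If $k$ is finite, only finitely many functions $\gamma$ occur for given $m$ and $n$.

The proof follows the syzygies of $F^{e*}M$ on the normalization. Up to isomorphism they repeat periodically, as in the finite field argument of \cite{Bre07}. Here a finiteness theorem for reflexive modules takes the place of the boundedness of semistable bundles. This is not enough for a non-normal ring, where we must know how the syzygies are embedded along the conductor. Our main point is that they have generators there whose coordinates are sums $\sum c_i\theta_i^q$, and the valuations of such sums can be controlled exactly. Several ideas are borrowed. The comparison of a module with its Frobenius push-forward comes from \cite{Mon83} and \cite{HMM04}, the passage to modules of finite length is a variant of the method of Vraciu \cite{Vra16}, and Lang's theorem is used as by Lange and Stuhler \cite{LS77}.

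\section{Reflexive modules}\label{secreflexive}
In this section $(B,\n)$ is a complete normal two-dimensional local domain of characteristic $p$ with perfect residue field, and $U=\Spec B\setminus\{\n\}$. A non-zero $B$-module $X$ is reflexive if and only if it has depth two, if and only if it is a second syzygy. In this case $\widetilde{X}|_U$ is locally free and $X=\Gamma(U,\widetilde{X})$.

For a matrix or a vector $A$ we write $A^{[q]}$ for its entrywise $q$-th power, and for a set $J$ of vectors we put $J^{[q]}=\{u^{[q]}:u\in J\}$. The Frobenius morphism is flat on the regular scheme $U$. So for a reflexive submodule $J\subseteq B^n$ the module
\begin{equation*}
J^{(e)}:=\Gamma(U,F^{e*}\widetilde{J})\cong(F^{e*}J)^{**}
\end{equation*}
is a submodule of $B^n$, namely the saturation of $BJ^{[q]}$ with respect to $\n$. Given an $m\times n$ matrix $A$ over $B$ we put
\begin{equation*}
S_e:=\ker\big(A^{[q]}:B^n\rightarrow B^m\big).
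\end{equation*}
By flatness $S_{e+j}=S_e^{(j)}$. In particular the isomorphism class of $S_e$ determines that of $S_{e+1}$.

We need the following result, which holds for every complete equicharacteristic Cohen-Macaulay isolated singularity with perfect residue field, see \cite[Chapter 6]{Yos90} and \cite[Chapter 15]{LW12}.

\begin{Theo}[Yoshino]\label{faithful}
There is a system of parameters $x,y$ of $B$ which annihilates $\Ext^1_B(X,Y)$ for every reflexive module $X$ and every finitely generated module $Y$.
\end{Theo}

We fix such $x,y$. Taking for $Y$ a syzygy of $X$, we see that multiplication by any $z\in(x,y)$ on a reflexive module factors through a finite free module. Pulling back this factorization along Frobenius, as we do next, is also the method of \cite[Lemma 1.8]{Lan26}. For the second assertion compare \cite{DS20}.

\begin{Lemma}\label{annihilation}
\begin{enumerate}
\item If $J\subseteq B^n$ is reflexive, then $(x^q,y^q)J^{(e)}\subseteq BJ^{[q]}\subseteq J^{(e)}$.
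\item For every $B$-module $M$ there is an integer $C$ such that $f^{Cq}H^0_{\n}(F^{e*}M)=0$ for all $f\in\n$ and all $e\geq0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $z\in\{x,y\}$ and factor multiplication by $z$ as $J\rightarrow B^s\rightarrow J$. Applying $\Gamma(U,F^{e*}(-))$ we factor multiplication by $z^q$ as $J^{(e)}\rightarrow B^s\rightarrow J^{(e)}$, where the second map sends the basis vectors into $J^{[q]}$. This proves (1).

For (2) write $M=B^m/I$ and let $J$ be the saturation of $I$, which is reflexive. Then $H^0_\n(F^{e*}M)=J^{(e)}/BI^{[q]}$, as in \cite[Lemma 3.1]{BC18}. Choose $h$ with $\n^h\subseteq(x,y)$ and $\n^hJ\subseteq I$. By (1) we can take $C=2h$.
\end{proof}

The next lemma is a consequence of the Maranda lifting argument in \cite{Yos90} and \cite{LW12}, which we repeat.

\begin{Lemma}\label{finiteness}
If the residue field of $B$ is finite, there are only finitely many isomorphism classes of reflexive modules of each rank.
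\end{Lemma}

\begin{proof}
Let $X$ be reflexive and let $z\in\{x,y\}$ be a non-zero divisor on a module $Y'$. For every map $g:X\rightarrow Y'/z^2Y'$, the induced map $X\rightarrow Y'/zY'$ lifts to $Y'$. Indeed its obstruction in $\Ext^1_B(X,Y')$ is $z$ times the obstruction of $g$.

Now let $X,Y$ be reflexive of rank $r$ with $X/(x^2,y^2)X\cong Y/(x^2,y^2)Y$. We lift first with $Y'=Y/x^2Y$ and $z=y$, and then with $Y'=Y$ and $z=x$. We obtain a map $X\rightarrow Y$ which is surjective modulo $(x,y)$. It is then surjective, and an isomorphism because the ranks agree. Finally $X/(x^2,y^2)X$ is a module of length $r\cdot l_B(B/(x^2,y^2))$ over a finite ring, so there are only finitely many possibilities for it.
\end{proof}

\begin{Prop}\label{periodicity}
Assume that the residue field of $B$ is algebraic over $\Fp$ and that the cokernel of $A$ has finite length. Then there are $e_0\geq0$ and $a\geq1$ such that $S_{e+a}\cong S_e$ for all $e\geq e_0$. If the residue field is finite, $e_0$ and $a$ can be bounded in terms of $B$ and $n$.
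\end{Prop}

\begin{proof}
The $S_e$ are reflexive of rank at most $n$, so the case of a finite residue field follows from Lemma \ref{finiteness}.

In general let $k$ be the residue field. By Artin \cite[Theorem 3.8]{Art69}, a complete local $k$-algebra with residue field $k$ and an isolated singularity is the completion of an algebra of finite type. So $B=k[[x_1,\dots,x_s]]/(f_1,\dots,f_l)$ with polynomials $f_i$. Choose $h$ with $\n^hB^m\subseteq AB^n$. If $A'\equiv A$ modulo $\n^{h+1}$, then $A'=A(1+E)$ for a matrix $E$ with entries in $\n$, hence $\ker A'^{[q]}\cong\ker A^{[q]}$. Thus we may assume that the entries of $A$ are polynomials too.

All these polynomials are defined over a finite field $k_0$. Put $B_0=k_0[[x_1,\dots,x_s]]/(f_1,\dots,f_l)$. The map $B_0\rightarrow B$ is faithfully flat with a field as closed fiber, so $B_0$ is a normal domain of dimension two. The modules $S_e$ are extended from the corresponding $B_0$-modules, and the first case applies.
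\end{proof}

\section{Frobenius sums}
Let $k$ be a perfect field of characteristic $p$, $V=k[[t]]$ and $K=k((t))$. We embed $K$ in the field of Hahn series $\Omega=\overline{k}((t^{\mathbb{R}}))$, with valuation $v$ and valuation ring $W$. This field is algebraically closed and spherically complete, with value group $\mathbb{R}$ and residue field $\overline{k}$, see \cite{Poo93}. Finite extensions $L$ of $K$ are taken inside $\Omega$. By Hensel's lemma such an $L$ contains its residue field $k_L\subseteq\overline{k}$. For a finitely generated $V$-module $Y$ we denote by $\tau(Y)$ the length of its torsion submodule.

\begin{Def}
A \emph{Frobenius sum} over a field $L$ of characteristic $p$ is a sequence $u_e=\sum_{i=1}^sc_i\theta_i^{q}$ with $c_i,\theta_i\in L$.

A real function of $q$ is \emph{nearly quasi-linear} if it equals $a(q)q+O(1)$ with $a$ periodic. It is \emph{quasi-linear} if for $q\gg0$ it equals $a(q)q+b(q)$ with $a$ and $b$ periodic and rational-valued.
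\end{Def}

The Frobenius sums over $L$ form a ring. Sequences of this kind are familiar from the Mordell-Lang problem in positive characteristic \cite{MS04}.

\begin{Lemma}\label{valuation}
Let $u$ be a Frobenius sum over $\Omega$. There is $d\geq1$ such that, on each residue class of $e$ modulo $d$, either $u_e=0$ for all $e\gg0$, or there are real numbers $a,b$ with $v(u_e)=aq+b$ for all $e\gg0$. If $u$ is a Frobenius sum over a finite extension $L$ of $K$, then $a$ and $b$ are rational. If moreover $k$ is finite, we can take $d=[k_L:\Fp]$.
\end{Lemma}

\begin{proof}
Assume for the moment the following property of $\overline{k}$:
\begin{equation}\label{zeroset}
\text{for each Frobenius sum $w$ over $\overline{k}$, the set $\{e:w_e=0\}$ is eventually periodic.}
\end{equation}
Since $\overline{k}$ is the residue field, every finite-dimensional $\overline{k}$-subspace of $\Omega$ has a basis with pairwise distinct valuations. Choose such bases $(\xi_l)$ for the span of the $c_i$ and $(\eta_j)$ for the span of the $\theta_i$. Then
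\begin{equation*}
u_e=\sum_{j,l}w_{jl,e}\,\xi_l\,\eta_j^{q},
\end{equation*}
where the $w_{jl}$ are Frobenius sums over $\overline{k}$. For $q\gg0$ the numbers $v(\xi_l)+qv(\eta_j)$ are pairwise distinct and their order does not depend on $q$. By \eqref{zeroset}, for a suitable $d$ the set of pairs $(j,l)$ with $w_{jl,e}\neq0$ is eventually constant on each class modulo $d$. This gives the first assertion.

Over $L$ we argue in the same way with $k_L$ in place of $\overline{k}$. Then $\xi_l,\eta_j\in L$ have rational valuations. If $k_L$ is finite, $w_{jl,e}$ depends only on $e$ modulo $[k_L:\Fp]$.

It remains to prove \eqref{zeroset}. We may assume that $\overline{k}$ has finite transcendence degree over $\Fp$, and we use induction on it. If it is zero, the $\theta_i$ lie in a finite field and the claim is clear. Otherwise $\overline{k}$ embeds in $k'((t^{\mathbb{R}}))$ for an algebraically closed field $k'$ of smaller transcendence degree. The lemma holds for $k'$ by induction, and it implies \eqref{zeroset}.
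\end{proof}

For sequences of $W$-submodules of an $\Omega$-vector space we write $X_e\approx X'_e$ if there is a constant $C$ with $t^CX_e\subseteq X'_e$ and $t^CX'_e\subseteq X_e$ for all $e\gg0$.

\begin{Def}
Let $X\cong V^s$ and let $(X_e)$ be a sequence of submodules of $X$, with $W$-spans $WX_e\subseteq\Omega^s$. The sequence is \emph{controlled} if there are $d\geq1$ and a finite extension $L$ of $K$ with the following property. On each class modulo $d$ there is a matrix $G_e$ of fixed format, with quotients of Frobenius sums over $L$ as entries, whose columns generate $WX_e$ for $e\gg0$. We call the least possible value of $\max(d,[L:K])$ the \emph{size} of the sequence.

The sequence is \emph{nearly controlled} if the same holds with $\Omega$ in place of $L$, and with the columns of $G_e$ generating a module $X_e'\approx WX_e$.
\end{Def}

Finite direct sums of (nearly) controlled sequences are (nearly) controlled, and the size of a direct sum is at most the product of the sizes.

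\begin{Lemma}\label{torsionlength}
Let $f:X\rightarrow Y$ be a linear map to a finitely generated $V$-module. If $(X_e)$ is nearly controlled, then $\tau(Y/f(X_e))$ is nearly quasi-linear. If $(X_e)$ is controlled, then this function is quasi-linear, and for finite $k$ its period is bounded in terms of $k$ and the size of $(X_e)$.
\end{Lemma}

\begin{proof}
Write $Y=V^{s'}/Y_1$ and lift $f$ to $f':X\rightarrow V^{s'}$. The sequence $Y_1+f'(X_e)$ is again (nearly) controlled, with the same $d$ and $L$. So we may assume that $f$ is the identity of $V^s$.

For a finitely generated $W$-submodule $Z\subseteq\Omega^s$ of rank $\rho$, let $\vol Z$ be the least valuation of a $\rho\times\rho$ minor of a matrix of generators. It depends only on $Z$, it does not increase when $Z$ is enlarged to a module of the same rank, and $\vol t^CZ=\vol Z+\rho C$. Hence $\approx$ changes $\vol$ by a bounded amount. By the elementary divisor theorem, $\tau(V^s/X_e)=\vol WX_e$.

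The minors of $G_e$ are quotients of Frobenius sums. By Lemma \ref{valuation}, after refining the residue classes, each minor is eventually zero or has valuation $aq+b$. So the rank is eventually constant on each class. The minimum of finitely many functions $aq+b$ is eventually one of them, and all assertions follow.
\end{proof}

Let $\Lambda$ be a finite commutative $V$-algebra, and write $\Lambda_L=\Lambda\otimes_VL$. There are finitely many $V$-algebra homomorphisms $\sigma:\Lambda\rightarrow\Omega$, and their images generate a finite extension $L_0$ of $K$. For every field $L$ between $L_0$ and $\Omega$, the ring $\Lambda_L$ is a product of local Artinian rings with residue field $L$, indexed by the $\sigma$. If $\varepsilon_\sigma$ denote the corresponding idempotents, then
\begin{equation}\label{power}
\lambda^q=\sum_\sigma\sigma(\lambda)^q\varepsilon_\sigma\qquad\text{for all }\lambda\in\Lambda_L\text{ and }q\geq\dim_K\Lambda_K .
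\end{equation}

\begin{Lemma}\label{curve}
Let $X$ be a $\Lambda$-module which is finite and free over $V$, and let $A$ be an $m\times n$ matrix over $\Lambda$. Then the images and the kernels of $A^{[q]}:X^n\rightarrow X^m$ form controlled sequences. If $k$ is finite, their sizes are bounded in terms of $\Lambda$.
\end{Lemma}

\begin{proof}
By \eqref{power}, for $e\gg0$ the matrix of this map in $V$-bases has Frobenius sums over $L_0$ as entries. This settles the images.

By Lemma \ref{valuation}, on suitable residue classes the matrix has constant rank $\rho$, and one fixed $\rho\times\rho$ minor $\Delta_e$ has the least valuation. Since $W$ is flat over $V$, the $W$-span of the kernel is the kernel over $W$. By Cramer's rule it has a basis whose coordinates are $0$, $1$, or $\pm\Delta'_e/\Delta_e$ for other $\rho\times\rho$ minors $\Delta'_e$.
\end{proof}

We now apply these notions to the syzygies of Section \ref{secreflexive}. Let $B$ be as there, containing $k$ and with residue field finite over $k$. Let $c,t$ be a system of parameters of $B$. Then $\Lambda=B/cB$ is finite and free over $V$.

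\begin{Prop}\label{key}
Let $A$ be an $m\times n$ matrix over $B$ and let $\overline{S}_e$ be the image of $S_e$ in $\Lambda^n$.
\begin{enumerate}
\item The sequence $(\overline{S}_e)$ is nearly controlled.
\item If $k$ is algebraic over $\Fp$ and the cokernel of $A$ has finite length, then $(\overline{S}_e)$ is controlled. If $k$ is finite, its size is bounded in terms of $B$, $c$, $t$ and $n$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) Put $\Lambda_W=\Lambda\otimes_VW$ and $X_e=W\overline{S}_e\subseteq\Lambda_W^n$. Choose $C$ with $t^C\in(x^p,y^p)$. By Lemma \ref{annihilation} we have
\begin{equation}\label{step}
t^CX_{e+1}\subseteq\Lambda_WX_e^{[p]}\subseteq X_{e+1}.
\end{equation}
Fix $\sigma$. The Frobenius map is bijective on $W$, so $Z_e:=\sigma(X_e)^{[1/q]}$ is a finitely generated $W$-submodule of $\Omega^n$. From \eqref{step} we get $t^{C/pq}Z_{e+1}\subseteq Z_e\subseteq Z_{e+1}$, and therefore
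\begin{equation*}
t^{C/q}Z_{e'}\subseteq Z_e\subseteq Z_{e'}\qquad\text{for all }e'\geq e.
\end{equation*}
Thus all $Z_e$ span the same $\Omega$-vector space $Z$. The additive norms $w_e(z)=\sup\{s\in\mathbb{R}:z\in t^sZ_e\}$ on $Z$ converge to a norm $w$ with $w_e\leq w\leq w_e+C/q$.

A finite-dimensional normed space over a spherically complete field has an orthogonal basis \cite[Section 2.4.4]{BGR84}. As the value group is $\mathbb{R}$, we can scale it to a basis $(z_{\sigma,i})_i$ of the $W$-module $Z_\infty=\{z:w(z)\geq0\}$. Raising $t^{C/q}Z_\infty\subseteq Z_e\subseteq Z_\infty$ to the $q$-th power we obtain
\begin{equation*}
\sigma(X_e)\approx\sum_iWz_{\sigma,i}^{[q]}.
\end{equation*}
Now fix $Q=p^a\geq\dim_K\Lambda_K$. Using \eqref{step}, \eqref{power}, and the fact that a power of $t$ multiplies every $\varepsilon_\sigma$ into $\Lambda_W$, we find
\begin{equation*}
X_{e+a}\approx\Lambda_WX_e^{[Q]}\approx\sum_\sigma\Lambda_W\,\varepsilon_\sigma\,\sigma(X_e)^{[Q]}\approx\sum_{\sigma,i}\Lambda_W\,\varepsilon_\sigma\, z_{\sigma,i}^{[qQ]}.
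\end{equation*}
So, up to $\approx$, the $W$-module $X_e$ is generated by the vectors $\lambda\varepsilon_\sigma z_{\sigma,i}^{[q]}$, with $\lambda$ in a $V$-basis of $\Lambda$. Their coordinates are Frobenius sums over $\Omega$.

(2) Let $e_0$ and $a$ be as in Proposition \ref{periodicity}, and put $Q=p^a$. We fix $e_1$ with $e_0\leq e_1<e_0+a$ and consider $e=e_1+ja$. Let $\mathcal{S}$ be the subbundle of $\mathcal{O}_U^n$ defined by $S_{e_1}$, of rank $r$. Choose an isomorphism $\phi:\mathcal{S}\rightarrow F^{a*}\mathcal{S}$. The composite
\begin{equation*}
\phi_j=F^{(j-1)a*}\phi\circ\dots\circ F^{a*}\phi\circ\phi
\end{equation*}
gives on global sections an isomorphism of $B$-modules $S_{e_1}\rightarrow S_e$.

Since $t$ is invertible in $\Lambda_{L_0}$, we can pull back along $\Spec\Lambda_{L_0}\rightarrow U$. Then $\mathcal{S}$ becomes a free direct summand of $\Lambda_{L_0}^n$. Let the columns of a matrix $D$ be a basis of it. The columns of $D^{[Q^j]}$ are a basis of the pull-back of $F^{ja*}\mathcal{S}$, and $\phi(D)=D^{[Q]}G$ for some $G\in GL_r(\Lambda_{L_0})$.

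We claim that $H^{[Q]}=GH$ has a solution $H\in GL_r(\Lambda_L)$ for some finite extension $L$ of $L_0$. By Lang's theorem \cite{Lan56}, the map $H\mapsto H^{[Q]}H^{-1}$ is surjective on $GL_r$ of an algebraically closed field. So for each $\sigma$ the equation $H^{[Q]}=\sigma(G)H$ has an invertible solution. It is defined over an extension of $L_0$ of degree at most $Q^{r^2}$, which is the degree of this system of equations. Let $L$ be the compositum of these extensions. We then have a solution modulo the nilradical of $\Lambda_L$. Starting from a lift of it, the iterates of the map $H\mapsto G^{-1}H^{[Q]}$ become constant, and the claim follows.

Replacing $D$ by $DH$ we achieve $\phi(D)=D^{[Q]}$, and hence $\phi_j(D)=D^{[Q^j]}$. Let $s_1,\dots,s_h\in S_{e_1}$ generate $S_{e_1}/cS_{e_1}$ over $V$, and write their images in $\Lambda_L^n$ as $Du_i$ with $u_i\in\Lambda_L^r$. Then $\overline{S}_e$ is generated over $V$ by the images of the $\phi_j(s_i)$, which are the vectors
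\begin{equation*}
D^{[Q^j]}u_1,\ \dots,\ D^{[Q^j]}u_h .
\end{equation*}
We have $Q^j=q/p^{e_1}$. So by \eqref{power} the coordinates of these vectors are, for $e\gg0$, Frobenius sums over $L^{1/p^{e_1}}$, which has degree $p^{e_1}$ over $L$. Letting $e_1$ vary proves that the sequence is controlled. If $k$ is finite, then $e_0$, $a$, $r$, and therefore all the degrees above, are bounded as claimed.
\end{proof}

\section{The generalized Hilbert-Kunz function in dimension $2$}
Let $(R,\m,k)$ be a two-dimensional Noetherian local ring of characteristic $p$. Let $M$ be an $R$-module with a minimal presentation matrix $A$ of format $m\times n$. It is convenient to allow a second module $N$ as coefficients. We denote by $S_e(N)$ and $M_e(N)=F^{e*}M\otimes_RN$ the kernel and the cokernel of $A^{[q]}:N^n\rightarrow N^m$, and we put
\begin{equation*}
gHK(M,N;q):=l_R\big(H^0_\m(M_e(N))\big),
\end{equation*}
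so that $gHK(M,q)=gHK(M,R;q)$.

We begin with three reductions. First, these lengths do not change under a flat local extension in which $\m$ generates the maximal ideal. So we can assume that $R$ is complete and $k$ is perfect, and we keep $k$ unchanged if it was perfect already. Second, the Frobenius push-forward $F^a_*N$ is then finitely generated and
\begin{equation}\label{shift}
gHK(M,N;p^aq)=gHK(M,F_*^aN;q).
\end{equation}
For $a\gg0$ the nilradical annihilates $F_*^aN$, and the right hand side can be computed over $R_{\mathrm{red}}$. Third, let $N_0=H^0_\m(N)$. The entries of $A$ lie in $\m$, so by the Artin-Rees lemma
\begin{equation}\label{artinrees}
A^{[q]}N^n\cap N_0^m=0\qquad\text{for }e\gg0.
\end{equation}
Hence $0\rightarrow N_0^m\rightarrow M_e(N)\rightarrow M_e(N/N_0)\rightarrow0$ is exact, and
\begin{equation}\label{depthzero}
gHK(M,N;q)=gHK(M,N/N_0;q)+m\,l_R(N_0)\qquad\text{for }e\gg0.
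\end{equation}

When $R$ is complete, we denote by $\p_1,\dots,\p_s$ the primes with $\dim R/\p_i=2$ and by $B_i$ the normalization of $R/\p_i$. If $k$ is perfect, the $B_i$ are rings as in Section \ref{secreflexive}, finite over $R$.

\begin{Lemma}\label{comparison}
Let $R$ be complete and reduced, with $k$ perfect. Put $r_i=l(N_{\p_i})$ and $P=\bigoplus_iB_i^{r_i}$.
\begin{enumerate}
\item There is an integer $C$ such that $f^{Cq}H^0_\m(M_e(N))=0$ for all $f\in\m$ and $e\gg0$.
\item If $M$ has finite length, then $gHK(M,N;q)-gHK(M,P;q)$ is nearly quasi-linear. It is quasi-linear if $k$ is algebraic over $\Fp$. If $k$ is finite, its period is bounded in terms of $R$, $N$ and $n$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By the third reduction we may assume $H^0_\m(N)=0$. The rings $R_{\p_i}$ are fields, so there is a map $N\rightarrow P$ which is an isomorphism at every $\p_i$. Its kernel $N_1$ and its cokernel are annihilated by some $c\in\m$ outside all the $\p_i$. By Artin-Rees, $c^jN\cap N_1=0$ for some $j\geq1$. Let $T'$ be the quotient of $N/c^jN$ by its $\m$-torsion. The kernel of $N\rightarrow P\oplus T'$ has finite length, so it is zero, and we obtain an exact sequence
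\begin{equation*}
0\rightarrow N\rightarrow P\oplus T'\rightarrow T\rightarrow0 .
\end{equation*}
After replacing $c$ by $c^{j+1}$, we have $cT=cT'=0$. Choose a coefficient field and an element $t$ such that $c,t$ is a system of parameters, and put $V=k[[t]]$. Then $R/cR$ is finite over $V$. For $R/cR$-modules the functor $H^0_\m$ is the $V$-torsion, and lengths over $R$ and $V$ agree. In particular $T'$ is free over $V$. None of these choices depends on $M$.

Let $Y_e\subseteq T^n$ be the image of $S_e(P)\oplus S_e(T')$. The snake lemma gives an exact sequence
\begin{equation}\label{snake}
0\rightarrow S_e(T)/Y_e\rightarrow M_e(N)\rightarrow M_e(P)\oplus M_e(T')\rightarrow M_e(T)\rightarrow0 .
\end{equation}
By \eqref{artinrees}, the module $T^n/S_e(T)\cong A^{[q]}T^n$ has no torsion for $e\gg0$. Therefore
\begin{equation*}
l_R\big(H^0_\m(S_e(T)/Y_e)\big)=\tau(T^n/Y_e).
\end{equation*}
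The map $P^n\rightarrow T^n$ factors through $(P/cP)^n$. So $Y_e$ is the image, under a fixed $V$-linear map, of a direct sum of sequences as in Proposition \ref{key} and Lemma \ref{curve}. By Lemma \ref{torsionlength}, $\tau(T^n/Y_e)$ is nearly quasi-linear. By \eqref{depthzero} and Lemmas \ref{curve} and \ref{torsionlength}, the functions $gHK(M,T';q)$ and $gHK(M,T;q)$ are quasi-linear.

For (1) we apply $H^0_\m$ to \eqref{snake}. The contributions of $S_e(T)/Y_e$ and $M_e(T')$ have length $O(q)$, and that of $M_e(P)$ is handled by Lemma \ref{annihilation}(2).

If $M$ has finite length, so do all the modules in \eqref{snake}, and for $e\gg0$
\begin{equation*}
gHK(M,N;q)-gHK(M,P;q)=\tau(T^n/Y_e)+gHK(M,T';q)-gHK(M,T;q).
\end{equation*}
This function is nearly quasi-linear. If $k$ is algebraic over $\Fp$, all the sequences involved are controlled, by Proposition \ref{key}(2). If $k$ is finite, their sizes are bounded in terms of $R$, $N$ and $n$. So Lemma \ref{torsionlength} gives the rest of (2).
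\end{proof}

\begin{Lemma}\label{reduction}
Let $R$ be complete and reduced, with $k$ perfect. Given $M$ and $N$, there are modules $M'$, $M''$ of finite length and an integer $\kappa$ such that
\begin{equation*}
gHK(M,N;q)=2\,gHK(M',N;q)-gHK(M'',N;q)-\kappa\qquad\text{for }e\gg0.
\end{equation*}
They can be presented with $m$ generators and at most $n+(s+1)m$ relations, and they serve also for every direct summand of $N$, with a possibly different $\kappa$. If $R$ is normal and $N=R$, the formula holds with $\kappa=0$ for all $e\geq0$.
\end{Lemma}

\begin{proof}
Let $N_i$ be the image of $N$ in $N_{\p_i}$. It is torsion-free over $R/\p_i$, so $H^0_\m(N_i)=0$, and $H^1_\m(N_i)$ has finite length by local duality. Choose $c_i\in\m\setminus\p_i$ annihilating $H^1_\m(N_i)$ and the kernel of $N\rightarrow N_i$. Choose $z_{i1},\dots,z_{i\rho_i}\in M$ forming a basis of $M_{\p_i}$, and let $\overline{M}$ be the quotient of $M$ by all the elements $c_i^2z_{ij}$. Then $\rho_i\leq m$ and $\dim\overline{M}\leq1$.

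Write $z^q$ for the image of $z\in M$ in $F^{e*}M$. The map $N\rightarrow M_e(N)$, $u\mapsto z_{ij}^q\otimes c_i^qu$, factors through $N_i$. Together these maps give $N^\sharp:=\bigoplus_iN_i^{\rho_i}\rightarrow M_e(N)$. This is an isomorphism at every $\p_i$, and hence injective. Precomposing it with multiplication by $c_i^q$ on $N_i^{\rho_i}$ we get an exact sequence
\begin{equation*}
0\rightarrow N^\sharp\rightarrow M_e(N)\rightarrow\overline{M}_e(N)\rightarrow0
\end{equation*}
whose first map is zero on $H^1_\m$. It follows that $gHK(M,N;q)=gHK(\overline{M},N;q)-\kappa$, where $\kappa=l_R(H^1_\m(N^\sharp))$.

Choose $f\in\m$ such that $\overline{M}/f\overline{M}$ has finite length. By Lemma \ref{comparison}(1), after replacing $f$ by a power, $f^q$ annihilates $H=H^0_\m(\overline{M}_e(N))$ for $e\gg0$. Moreover $f$ is a non-zero divisor on $E=\overline{M}_e(N)/H$. Hence
\begin{equation*}
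l_R\big(\overline{M}_e(N)/f^{jq}\overline{M}_e(N)\big)=l_R(H)+j\cdot l_R(E/f^qE)\qquad\text{for }j=1,2,
\end{equation*}
and we take $M'=\overline{M}/f\overline{M}$ and $M''=\overline{M}/f^2\overline{M}$. The same $c_i$ and $f$ work for the direct summands of $N$. If $N=R$ is normal, then $\kappa=0$, and Lemma \ref{annihilation}(2) provides an $f$ that works for all $e\geq0$.
\end{proof}

\begin{Theo}\label{main}
Let $(R,\m,k)$ be a two-dimensional Noetherian local ring of prime characteristic $p$ and let $M$, $N$ be finitely generated $R$-modules. Then
\begin{equation*}
gHK(M,N;q)=e_{gHK}(M,N)\,q^2+\beta(q)\,q+\gamma(q),
\end{equation*}
where $e_{gHK}(M,N)$ is a real number, $\beta$ is periodic and $\gamma$ is bounded.

If $k$ is algebraic over $\Fp$, then $e_{gHK}(M,N)$ and all values of $\beta$ and $\gamma$ are rational, and $\gamma$ is eventually periodic.

If $k$ is finite, then $\beta$ and $\gamma$ have a common eventual period which depends only on $R$, on $N$, and on the numbers of generators and relations of $M$.
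\end{Theo}

\begin{proof}
By the first two reductions we may assume that $R$ is complete and reduced and that $k$ is perfect. By Lemma \ref{reduction} we may assume that $M$ has finite length. These steps keep the size of a presentation bounded.

Put $\varphi(e)=gHK(M,N;p^e)$, so that $\varphi(e+1)=gHK(M,F_*N;p^e)$ by \eqref{shift}. The field $R_{\p_i}$ has degree $p^2$ over its subfield of $p$-th powers. So the module which Lemma \ref{comparison} attaches to $F_*N$ is the direct sum of $p^2$ copies of $P$. We apply that lemma to $N$ and to $F_*N$. The terms involving $P$ cancel, and we get
\begin{equation*}
\varphi(e+1)-p^2\varphi(e)=a(e)p^e+b(e)\qquad\text{for all }e\geq0,
\end{equation*}
with $a$ periodic and $b$ bounded. Dividing by $p^{2e+2}$ and summing, we see that $\varphi(e)/q^2$ converges to a real number $\alpha$ and that
\begin{equation*}
\varphi(e)=\alpha q^2-\Big(\sum_{j\geq0}\frac{a(e+j)}{p^{j+2}}\Big)q-\sum_{j\geq0}\frac{b(e+j)}{p^{2j+2}}.
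\end{equation*}
The first sum is periodic in $e$ and the second one is bounded.

If $k$ is algebraic over $\Fp$, then $a$ and $b$ take rational values and $b$ is eventually periodic. So both sums are rational, and the second one is eventually periodic. Since $\varphi(e)$ is an integer, $\alpha$ is rational too. Finally, a common eventual period of $a$ and $b$ is one for both sums. For finite $k$ it is bounded as in Lemma \ref{comparison}(2), and the factorial of the bound is a period for all $M$.
\end{proof}

\begin{Rem}
For the second assertion, the hypothesis on $k$ enters only through Proposition \ref{periodicity}. So it also holds for complete rings with any perfect residue field, whenever each $B_i$ has finitely many reflexive modules of each rank. This is the case for instance if the $B_i$ are regular.
\end{Rem}

\begin{Cor}
Let $G_\bullet$ be a complex of finite free $R$-modules and let $i$ be an integer. Then the conclusions of Theorem \ref{main} hold for $h(q)=l_R\big(H^0_\m(H_i(F^{e*}G_\bullet\otimes_RN))\big)$. If $k$ is algebraic over $\Fp$, then for some $d\geq1$
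\begin{equation*}
(1-p^2z)(1-p^dz^d)(1-z^d)\sum_{e\geq0}h(p^e)z^e
\end{equation*}
is a polynomial. In particular the generating series of $gHK(M,p^e)$, of the classical Hilbert-Kunz function of any $\m$-primary ideal, and of the lengths of $\Tor_i^R(k,F^e_*R)$ are rational functions.
\end{Cor}

\begin{proof}
After splitting off a trivial complex, the differential $G_i\rightarrow G_{i-1}$ has entries in $\m$. Let $M$ be the cokernel of $G_{i+1}\rightarrow G_i$. The $i$-th homology is a submodule of $M_e(N)$, and by \eqref{artinrees} the quotient has no $\m$-torsion for $e\gg0$. So $h(q)=gHK(M,N;q)$ for $e\gg0$, and Theorem \ref{main} applies.
\end{proof}

\begin{Cor}\label{associativity}
If $R$ is complete and $k$ is perfect, then $e_{gHK}(M,N)=\sum_il(N_{\p_i})\,e_{gHK}(M,B_i)$.
\end{Cor}

\begin{proof}
Replacing $N$ by $F^a_*N$ multiplies both sides by $p^{2a}$, so we may assume that $R$ is reduced. For $M$ of finite length the formula follows from Lemma \ref{comparison}(2). In general we apply Lemma \ref{reduction} to $M$ and $N\oplus\bigoplus_iB_i$.
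\end{proof}

\begin{Cor}\label{graded}
Let $R$ be a two-dimensional finitely generated $\mathbb{N}$-graded algebra over a field $R_0=k$ of characteristic $p$, and let $M$ be a graded module. Then $e_{gHK}(M)$, computed at $R_+$, is rational.
\end{Cor}

\begin{proof}
We may assume that $k$ is algebraically closed. The minimal primes of $R$ are homogeneous and remain prime in the completion at $R_+$. So by Corollary \ref{associativity} we may assume that $R$ is a domain, and we may replace it by a finite extension domain.

Adjoining roots of the homogeneous generators, we embed $R$ in a standard graded domain finite over it. Let $Y$ be the normalization of the corresponding projective curve, of genus $g$, and let $\mathcal{L}$ be the pull-back of $\mathcal{O}(1)$. Choose $a$ with $p^a\deg\mathcal{L}\geq2g+1$. Then $R'=\bigoplus_j\Gamma(Y,\mathcal{L}^{p^aj})$ is normal and standard graded. Taking $p^a$-th powers of sections gives a finite injective ring homomorphism $R\rightarrow R'$, which preserves degrees and is bijective on $k$. The multiplicity of the graded $R'$-module $M\otimes_RR'$ is rational by \cite[Theorem 3.2]{BC18}.
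\end{proof}

\begin{Ex}\label{exsharp}
Let $p\equiv\pm2$ modulo $5$ and $R=\Fp[[x,y,z]]/(x^5-y^5)$. By Monsky's computation for the curve $x^5=y^5$ in \cite{Mon83}, we have $gHK(k,q)=5q^2-4q$ for even $e$ and $gHK(k,q)=5q^2-6q$ for odd $e$. So $\beta$ need not be constant.

For the three-dimensional ring $\mathbb{F}_5[[x_1,\dots,x_4]]/(x_1^4+\dots+x_4^4)$, Han and Monsky \cite{HM93} found $gHK(k,q)=\frac{168}{61}q^3-\frac{107}{61}3^e$. This is not eventually a quasi-polynomial in $q$, so the theorem does not extend to dimension three.
\end{Ex}

\section{The vanishing of the linear term}
We first treat normal rings. The following lemma is close in spirit to the local correction terms in the Riemann-Roch formula for normal surfaces, see \cite{Lan22}.

\begin{Lemma}\label{small}
Let $B$ be as in Section \ref{secreflexive} and let $N$ be a reflexive $B$-module. There is a constant $C$ with the following property. For every exact sequence
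\begin{equation*}
0\rightarrow S\rightarrow B^n\xrightarrow{A}B^m\rightarrow M\rightarrow0
\end{equation*}
with $M$ of finite length, the number $l_B(M\otimes_BN)-\rank(N)\,l_B(M)$ depends only on the isomorphism class of $S$, and its absolute value is at most $C(n-m)$.
\end{Lemma}

\begin{proof}
Put $r=n-m=\rank S$. We call a number attached to the sequence \emph{small} if it depends only on the isomorphism class of $S$ and is bounded in absolute value by a fixed multiple of $r$. A reflexive module of rank $\rho$ needs at most $\rho\cdot l_B(B/(x,y))$ generators. So the Betti numbers $b_0(S)$ and $b_1(S)$ are small.

First we show that $l_B(\Tor_i(S,Y))$ is small for every fixed module $Y$ and $i\geq1$. Passing to a syzygy of $Y$ and then to a prime filtration, we may assume that $i=1$ and $Y=B/\p$ with $\p\neq0$. Then $Y$ is a finite module over a discrete valuation ring. So the number of generators of the subquotient $\Tor_1(S,Y)$ of $Y^{b_1(S)}$ is at most a fixed multiple of $r$. This module is annihilated by $(x,y)$, and the claim follows.

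Next we show that
\begin{equation*}
\chi(Y):=\sum_{i=0}^2(-1)^il_B(\Tor_i(M,Y))-\rank(Y)\,l_B(M)
\end{equation*}
is small for every fixed $Y$. The three Tor modules are the homology of $S\otimes Y\rightarrow Y^n\rightarrow Y^m$. For an exact sequence $0\rightarrow Y'\rightarrow Y\rightarrow Y''\rightarrow0$, the long exact sequence shows that $\chi(Y')-\chi(Y)+\chi(Y'')$ is the length of the kernel of $S\otimes Y'\rightarrow S\otimes Y$. This kernel is a quotient of $\Tor_1(S,Y'')$, so its length is small. We have $\chi(B)=0$ and $\chi(B/\n)=b_0(S)-r$. It therefore remains to treat the normalization $Y$ of $B/\p$, for a prime $\p$ of height one.

Let $\nu$ be the valuation of $Y$, scaled so that $\nu(f)=l_B(Y/fY)$, and let $D$ be a matrix whose columns generate $S$. Then $\Tor_0(M,Y)$ and $\Tor_1(M,Y)$ have lengths $\nu(I_m(A))$ and $\nu(I_r(D))$, where $I_j$ denotes the ideal of $j\times j$ minors. The module $\Tor_2(M,Y)$ is the torsion of $S\otimes Y$. It has at most $b_0(S)$ generators over $Y$ and is annihilated by $(x,y)$, so its length is small.

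On $U$ the line bundle $\bigwedge^r\widetilde{S}\subseteq\bigwedge^r\mathcal{O}_U^n$ is generated by the vector $\omega$ of signed maximal minors of $A$. So $(\bigwedge^rS)^{**}=B\omega$. The image of $\bigwedge^rS$ in this module is $\mathfrak{a}\omega$, for an ideal $\mathfrak{a}$ depending only on $S$, and $I_r(D)=\mathfrak{a}I_m(A)$. Taking the $r$-th exterior power of a factorization of $x$ or $y$ through a free module shows that $x^r,y^r\in\mathfrak{a}$. Hence $\nu(I_r(D))-\nu(I_m(A))=\nu(\mathfrak{a})$ is small, and so is $\chi(Y)$.

Finally $N$ is a second syzygy of some module $Y$. So $\Tor_i(M,N)\cong\Tor_{i+2}(M,Y)\cong\Tor_i(S,Y)$ has small length for $i=1,2$. Since $\chi(N)$ is small, the lemma follows.
\end{proof}

\begin{Theo}\label{uniform}
Let $R$ be a two-dimensional Noetherian local ring of characteristic $p$ with perfect residue field $k$ and normal completion. There is a constant $C$, depending only on $R$, such that every module $M$ with $m$ generators and $n$ relations satisfies
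\begin{equation*}
gHK(M,q)=e_{gHK}(M)q^2+\gamma_M(q),\qquad|\gamma_M(q)|\leq C(m+n)\quad\text{for all }q\geq1.
\end{equation*}
If $k$ is finite, then for fixed $m$ and $n$ only finitely many functions $\gamma_M$ occur, and the multiplicities $e_{gHK}(M)$ have a common denominator.
\end{Theo}

\begin{proof}
We may assume that $R=B$ is complete. Let $M$ have finite length. We apply Lemma \ref{small} to the matrices $A^{[q]}$ and to the reflexive module $N=F_*B$ of rank $p^2$. This gives
\begin{equation*}
gHK(M,pq)-p^2gHK(M,q)=\delta(S_e),
\end{equation*}
where $\delta$ is a function on isomorphism classes with $|\delta(S_e)|\leq C_1(n-m)$. Summing as in the proof of Theorem \ref{main} we obtain
\begin{equation*}
\gamma_M(q)=-\sum_{j\geq0}\frac{\delta(S_{e+j})}{p^{2j+2}}.
\end{equation*}
So $|\gamma_M|\leq C_1(n-m)$, and the function $\gamma_M$ is determined by the isomorphism class of $S_0$.

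For arbitrary $M$, Lemma \ref{reduction} gives $\gamma_M=2\gamma_{M'}-\gamma_{M''}$, where $M'$ and $M''$ have second syzygies of rank at most $m+n$. This proves the bound. The finiteness follows from Lemma \ref{finiteness}. The last claim holds because $e_{gHK}(M)$ is rational and $e_{gHK}(M)+\gamma_M(1)$ is an integer.
\end{proof}

Recall that a local ring is \emph{geometrically unibranch} if its reduction is a domain whose normalization is local, with purely inseparable extension of residue fields.

\begin{Theo}\label{unibranch}
Let $R$ be a complete two-dimensional Noetherian local ring of characteristic $p$ with perfect residue field. The following are equivalent.
\begin{enumerate}
\item $gHK(M,q)=e_{gHK}(M)q^2+O(1)$ for every module $M$.
\item The same holds for $M=R/I$ whenever $I$ is generated by two elements.
\item $R$ has no associated prime of dimension one, and $R_\p$ is geometrically unibranch for every prime $\p\neq\m$.
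\end{enumerate}
\end{Theo}

\begin{proof}
By \eqref{depthzero} we may assume $H^0_\m(R)=0$. We start with two remarks about the case where all associated primes of $R$ have dimension two. Let $\mathcal{Q}$ be the total ring of fractions.

First, the ring $R'\subseteq\mathcal{Q}$ of sections over the punctured spectrum has depth two, and $R'/R\cong H^1_\m(R)$ has finite length. So by the snake lemma
\begin{equation}\label{S2}
gHK(M,R;q)=gHK(M,R';q)+O(1)\qquad\text{for $M$ of finite length.}
\end{equation}

Second, for $\p\neq\m$ the ring $R_\p$ is geometrically unibranch if and only if every $f\in\mathcal{Q}$ which is integral over $R$ satisfies $f^q\in R_\p$ for $q\gg0$. Indeed, nilpotents play no role in either condition. If $R_\p$ is geometrically unibranch, then some $f^q$ lies in $R_\p$ modulo the maximal ideal of the normalization, and a power of that ideal lies in the conductor. Conversely, the condition on powers makes the normalization a universal homeomorphism.

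$(3)\Rightarrow(1)$. By \eqref{shift} and Lemma \ref{reduction} we may assume that $M$ has finite length. The normalization $\prod_iB_i$ of $R_{\mathrm{red}}$ is generated by finitely many elements. A lift to $\mathcal{Q}$ of each of them lies in $R_\p$ for all but finitely many $\p$. By the second remark, for $a\gg0$ the map $f\mapsto f^{p^a}$ induces a ring homomorphism $\prod_iB_i\rightarrow R'$. Hence $F_*^aR'=\bigoplus_iN_i$, where $N_i$ is a reflexive $B_i$-module. By Lemma \ref{small} and Theorem \ref{uniform}, each $gHK(M,N_i;q)$ is a constant times $q^2$ up to a bounded term. We conclude by \eqref{shift} and \eqref{S2}.

$(1)\Rightarrow(2)$ is trivial.

$(2)\Rightarrow(3)$. Let $J$ be the largest ideal of $R$ which has dimension at most one as a module, and suppose $J\neq0$. Then $\dim J=1$, and the first remark applies to $\overline{R}=R/J$. Let $f,g$ be a system of parameters. Since $\overline{R}$ has finite colength in a module of depth two, the first Koszul homology of $f^q,g^q$ on $\overline{R}$ has bounded length, and $l_R(\overline{R}/(f^q,g^q)\overline{R})=\alpha q^2+O(1)$ for a constant $\alpha$. Therefore
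\begin{equation*}
gHK(R/(f,g),q)=\alpha q^2+l_R\big(J/(f^q,g^q)J\big)+O(1).
\end{equation*}
The middle term lies between two positive multiples of $q$, which contradicts (2). So $J=0$.

Suppose now that $R_\p$ is not geometrically unibranch for some $\p\neq\m$. Then there is $f\in\mathcal{Q}$, integral over $R$, with $f^q\notin R_\p$ for all $q$. Choose a non-zero divisor $c\in\m$ with $cf\in R$, and complete it to a system of parameters $c,t$. Then $c\in\p$ and $t\notin\p$. Put $I=(c,ctf)$. Each $IB_i=cB_i$ is principal, so $e_{gHK}(R/I)=0$ by Corollary \ref{associativity}.

On the other hand $I^{[q]}$ is isomorphic to $E_q=R+Rt^qf^q$. Let $E_q'=R+Rf^q$. The module $E'_q/R$ is annihilated by $c^q$, and by no power of $t$ because it is non-zero at $\p$. By Nakayama's lemma, $E'_q/E_q=(E'_q/R)/t^q(E'_q/R)$ has finite length at least $q$. It embeds in $H^1_\m(E_q)$, since $H^0_\m(E'_q)=0$. The exact sequence
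\begin{equation*}
0\rightarrow H^0_\m(R/I^{[q]})\rightarrow H^1_\m(I^{[q]})\rightarrow H^1_\m(R)
\end{equation*}
now gives $gHK(R/I,q)\geq q-l_R(H^1_\m(R))$. This contradicts (2).
\end{proof}

\begin{Ex}
Let $R=k[[x,y,z]]/(x^2-y^2z)$ be the Whitney umbrella over a perfect field, and let $I=(x,y)$. For odd $p$ we have $I^{[q]}=(y^q,xy^{q-1}z^{(q-1)/2})$. Using the basis $1,x$ of $R$ over $k[[y,z]]$ we find
\begin{equation*}
gHK(R/I,q)=\frac{q-1}{2}.
\end{equation*}
For $p=2$ the residue field extension along the singular line is purely inseparable. So by Theorem \ref{unibranch} no module has a linear term, although $R$ is not normal.
\end{Ex}

\end{document}
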